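\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}

\newcommand\br{\mathbb{R}}
\newcommand\bc{\mathbb{C}}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\n{\mathfrak n}
\newcommand\m{\mathfrak m}
\newcommand\s{\mathfrak s}
\newcommand\z{\mathfrak z}
\newcommand\q{\mathfrak q}
\newcommand\ag{\mathfrak a}
\newcommand\ig{\mathfrak i}
\newcommand\rg{\mathfrak r}
\newcommand\tg{\mathfrak t}
\newcommand\slg{\mathfrak{sl}}
\newcommand\su{\mathfrak{su}}
\newcommand\cC{\mathcal C}
\newcommand\ve{\varepsilon}
\newcommand\<{\langle}
\renewcommand\>{\rangle}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\ric{ric}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Span{Span}
\DeclareMathOperator\rad{rad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
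\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Abelian ideals and Lie groups of negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solvable Lie group has a left-invariant metric of negative Ricci curvature if and only if some element of its Lie algebra acts with positive trace on every nonzero abelian ideal. This settles the rank reduction and the convex cone conjectures of Nikolayevsky and Nikonorov, and the conjectures of Lauret and Will on Ricci negative derivations. The same criterion holds for large classes of non-solvable groups, including all groups with a split Levi factor except those locally isomorphic to $\mathrm{SL}(2,\br)$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

For most sign conditions on the curvature, the Lie groups carrying a left-invariant metric of that sign have been described algebraically. Negative sectional curvature was treated by Heintze \cite{Hei} and positive Ricci curvature by Milnor \cite{Mil}, and Ricci-flat homogeneous spaces are flat \cite{AK}. Negative Ricci curvature has been the exception. Let us call a real Lie algebra \emph{Ricci negative} if it has an inner product with $\Ric<0$. A unimodular Ricci negative algebra is semisimple \cite{DM,DLM}, and many simple examples are known \cite{LDM,DLM}.

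Nikolayevsky and Nikonorov \cite{NN} began the study of the solvable case. Let $\g$ be solvable, with the nilradical $\n$. By their Theorem~2, $\g$ is Ricci negative if for some $Y\in\g$ the spectrum of $\ad_Y$ on $\n$ lies in the open right half-plane. Conversely, if $\g$ is Ricci negative, then some $\ad_Y$ has positive trace and has this property on the centre of $\n$. They closed the gap between the two conditions for abelian, Heisenberg and standard filiform $\n$, and Nikolayevsky \cite{Nik} closed it for all filiform $\n$. For rank one extensions in which the derivation is required to be symmetric, Der\'e and Lauret \cite{DL} gave a criterion in terms of the moment map. Lauret and Will \cite{LW} attached a convex cone of derivations to $\n$ and conjectured that it gives all such extensions; Guti\'errez \cite{Gut} confirmed this for $\dim\n\le5$ and for the Heisenberg and standard filiform algebras.

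In this paper we answer the question of \cite{NN} for an arbitrary nilradical: \emph{which solvable Lie algebras are Ricci negative?}

\begin{definition*}
An element $Y$ of a Lie algebra $\g$ is \emph{expanding} if $\Tr(\ad_Y)_{|\ig}>0$ for every nonzero abelian ideal $\ig$ of $\g$.
\end{definition*}

\begin{theorem}\label{t:solv}
A solvable Lie algebra is Ricci negative if and only if it contains an expanding element. Moreover, the expanding elements are precisely the mean curvature vectors of the inner products with $\Ric<0$.
\end{theorem}

The necessity is a short and known computation. It is stated in this generality by Li \cite[Lemma~2.3]{Li}, and special cases of it occur in \cite{NN,Nik}. Our contribution is that there is no other obstruction.

Theorem~\ref{t:solv} can be expressed in terms of the nilradical. The real semisimple part $D^\br$ of a derivation $D$ is again a derivation. For a nilpotent algebra $\n\ne0$, fix a maximal abelian algebra $\tg$ of derivations diagonalisable over $\br$. It is unique up to conjugation by automorphisms. Put
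\[
\cC(\n)=\{D\in\tg : \Tr D_{|\ig}>0 \text{ for all nonzero $\tg$-invariant abelian ideals } \ig\subset\n\}.
\]
Each of these traces is a sum of weights of $\tg$ on $\n$, so only finitely many inequalities occur. Hence $\cC(\n)$ is an open convex polyhedral cone, possibly empty.

\begin{theorem}\label{t:cone}
Let $\g$ be a solvable Lie algebra with the nilradical $\n\neq0$.
\begin{enumerate}[{\rm (1)}]
\item The algebra $\g$ is Ricci negative if and only if, for some $Y\in\g$, the derivation $((\ad_Y)_{|\n})^\br$ is conjugate by an automorphism of $\n$ to an element of $\cC(\n)$.
\item The algebra $\g$ is Ricci negative if and only if some subalgebra $\br Y\oplus\n$ is.
\item For every $D\in\cC(\n)$, the extension $\br Y\ltimes\n$ with $(\ad_Y)_{|\n}=D$ has an inner product with $\Ric<0$ such that $Y\perp\n$ and all the elements of $\tg$ are symmetric.
\end{enumerate}
\end{theorem}

Assertions (1) and (2) answer the question on linear inequalities and the question on rank reduction in \cite[Section~6]{NN}; these are Conjectures~2.7 and~2.8 of \cite{LW}. The other conjectures of \cite{LW} mentioned in Remark~\ref{rem:LW} below also follow.

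It is natural to ask whether solvability matters at all. Ricci negative algebras which are neither solvable nor semisimple were found by Will \cite{Wil} and by E.~Lauret and Will \cite{ELW}. The most general result known to us is \cite[Theorem~1.1]{Li}. It assumes that for some $Y$ in the radical the whole spectrum of $\ad_Y$ on $\n$ lies in the right half-plane, and that the noncompact part of the Levi subalgebra is the sum of a Ricci negative algebra and copies of $\slg(2,\br)$. We need neither assumption, but we have to exclude one kind of factor which that theorem allows. Call a simple ideal of a Levi subalgebra of $\g$ an \emph{exceptional factor} if it is isomorphic to $\su(2)$ and its representation on $\g$ contains the real four-dimensional module $\bc^2$.

\begin{theorem}\label{t:levi}
Let $\g$ be a Lie algebra with the radical $\rg$.
\begin{enumerate}[{\rm (1)}]
\item If $\g$ is Ricci negative, then so is $\rg$.
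\item Suppose $\g$ has no simple ideals and no exceptional factors. Then $\g$ is Ricci negative if and only if it contains an expanding element, and if and only if $\rg$ is Ricci negative.
\end{enumerate}
\end{theorem}

A simple ideal of $\g$ is a direct summand. Compact ones cannot occur in a Ricci negative algebra (\cite{JP}; see \cite[Lemma~2.2]{Li}). We can handle almost all the quasi-split ones, a class which contains the split and the complex simple algebras.

\begin{theorem}\label{t:split}
Suppose that a Levi subalgebra of $\g$ is quasi-split, that $\g\not\cong\slg(2,\br)$, and that no ideal of $\g$ is isomorphic to $\slg(2,\bc)$ or $\su(2,1)$. Then $\g$ is Ricci negative if and only if it contains an expanding element.
\end{theorem}

As $\slg(2,\br)$ is not Ricci negative \cite{Mil}, this is a complete answer when the Levi subalgebra is split. In particular, $\mathrm{Sp}(2,\br)$ and the split group $G_2$, listed as open cases in \cite[Section~2.2]{LW}, have left-invariant metrics with $\Ric<0$.

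After the preliminaries in Section~\ref{s:pre}, we prove the four theorems in Sections~\ref{s:solv}--\ref{s:split}. The main argument is an induction, in which one factors out an abelian ideal with the least possible trace. We do not obtain a classification of all Ricci negative Lie algebras; the remaining cases are listed in Section~\ref{s:q}.

\section{Preliminaries}\label{s:pre}

Throughout, $\rg=\rad\g$ and $\n$ are the radical and the nilradical of $\g$. Recall that $[\g,\g]\cap\rg=[\g,\rg]\subset\n$. A \emph{character} is a one-form vanishing on $[\g,\g]$, and an ideal is \emph{characteristic} if all derivations preserve it. The trace of $\ad_Y$ on an ideal is a character, so the $\rg$-component of an expanding element in a Levi decomposition is again expanding. We write $A^t$ for the adjoint of an operator and $A^s=\frac12(A+A^t)$.

\subsection{The Ricci curvature}

Let $\g$ be a metric Lie algebra with an orthonormal basis $\{E_i\}$ and the Killing form $B$. For $Y\in\g$ define the quadratic form
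\begin{equation}\label{eq:r}
r_Y(X)=-\<[Y,X],X\>-\tfrac12B(X,X)-\tfrac12\sum\nolimits_i\|[X,E_i]\|^2+\tfrac14\sum\nolimits_{i,j}\<[E_i,E_j],X\>^2 .
\end{equation}
The Ricci curvature is $\ric=r_H$, where the \emph{mean curvature vector} $H$ is given by $\<H,X\>=\Tr\ad_X$ \cite[Section~2.1]{NN}. It will be convenient to keep $Y$ free until the last step.

Let $\rho$ be a representation of a metric Lie algebra $\h$, with an orthonormal basis $\{E_j\}$, on a Euclidean space $V$. Put
\[
Q(X)=\Tr\big((\rho(X)^s)^2\big),\qquad M=\tfrac12\sum\nolimits_j[\rho(E_j),\rho(E_j)^t].
\]
For the orthogonal semidirect product $\h\ltimes V$ with $V$ abelian, and for $X,Y\in\h$, $v\in V$, formula \eqref{eq:r} gives
\begin{equation}\label{eq:semi}
r_Y(X+v)=r^{\h}_Y(X)-Q(X)+\<(M-\rho(Y)^s)v,v\> .
\end{equation}
There are no mixed terms, because $X+v\mapsto X-v$ is an isometric automorphism fixing $Y$.

\subsection{Degeneration along an abelian ideal}\label{ss:deg}

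Let $V$ be an abelian ideal of $\g$, and identify $\h=\g/V$ with a linear complement to $V$. The bracket of $\g$ differs from that of $\h\ltimes V$ by a map $\omega:\Lambda^2\h\to V$. The change of basis $X+v\mapsto X+\delta v$ replaces $\omega$ by $\delta\omega$. Letting $\delta\to0$ we see, as in \cite[Proposition~1]{NN}, that a strict inequality between quadratic forms which depend continuously on the bracket passes from $\h\ltimes V$ to $\g$. The resulting inner product on $\g$ is unchanged on the complement, makes it orthogonal to $V$, and is rescaled on $V$.

\subsection{Technical lemmas}

The first lemma is quoted from \cite[Lemma~2]{NN}.

\begin{lemma}\label{l:gen}
Given a solvable subalgebra of $\mathfrak{gl}(V)$, the inner products for which it contains no nonzero skew-symmetric operator form an open dense set.
\end{lemma}

\begin{lemma}\label{l:lat}
Let $D$ be an operator on $V$, and let $\mathcal L\ni0$ be a family of $D$-invariant subspaces closed under sums and intersections. Suppose $\Tr D_{|W}\le0$ for some nonzero $W\in\mathcal L$. Then such a $W$ can be chosen invariant under all the elements of $\mathrm{GL}(V)$ which commute with $D$ and permute $\mathcal L$.
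\end{lemma}

\begin{proof}
The function $d(W)=\Tr D_{|W}$ takes finitely many values, and $d(U+W)+d(U\cap W)=d(U)+d(W)$. So the sum of two minimisers of $d$ on $\mathcal L$ is a minimiser. The largest minimiser is nonzero and has the required properties.
\end{proof}

The next lemma is a variant of King's criterion for representations of quivers \cite{Kin}. Since $D$ need not be semisimple or commute with the other operators, we use a fixed point argument in place of the usual minimisation. The grading is trivial except in Section~\ref{s:cone}.

\begin{lemma}\label{l:king}
Let $A_1,\dots,A_m$ be homogeneous operators on a graded space $V$, and let $D\in\Span(A_1,\dots,A_m)$ have degree zero. Suppose $\Tr D_{|W}>0$ for every nonzero graded subspace $W$ invariant under all the $A_j$. Then $V$ has an inner product for which the grading is orthogonal and $\frac12\sum_j[A_j,A_j^t]<D^s$.
\end{lemma}

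\begin{proof}
Fix an inner product for which the grading is orthogonal, and let $\mathcal S$ be the space of symmetric operators of degree zero. For $\alpha\in\mathcal S$ write $A^\alpha=e^{-\alpha}Ae^{\alpha}$, and define $\Psi:\mathcal S\to\mathcal S$ by
\[
\Psi(\alpha)=(D^\alpha)^s-\tfrac12\sum\nolimits_j[A_j^\alpha,(A_j^\alpha)^t]-e^{-\alpha}.
\]
If $\Psi(\alpha)=0$, then $\<e^{-\alpha}\cdot,e^{-\alpha}\cdot\>$ is the required inner product.

Let $\alpha\ne0$, and let $\{e_p\}$ be a homogeneous orthonormal basis with $\alpha e_p=a_pe_p$. For $u>0$,
\[
\Tr(\Psi(u\alpha)\alpha)=\Tr(D\alpha)+\tfrac12\sum_{j,p,q}(a_q-a_p)e^{2u(a_q-a_p)}\<A_je_q,e_p\>^2-\sum_pa_pe^{-ua_p}.
\]
Every term is nondecreasing in $u$. As $u\to\infty$ the expression tends to $+\infty$, unless all $a_p\ge0$ and all the subspaces $W_c=\Span(e_p:a_p\ge c)$ are invariant under the $A_j$. In that case it tends to
\[
\Tr(D\alpha)=\int_0^\infty\Tr D_{|W_c}\,dc>0 .
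\]
Thus the open subsets $\{\alpha:\Tr(\Psi(u\alpha)\alpha)>0\}$ of the unit sphere of $\mathcal S$ increase with $u$ and cover it. By compactness, one of them is the whole sphere. So $\Psi$ points outwards on the boundary of a ball, and it has a zero by Brouwer's theorem.
\end{proof}

The last lemma explains why only abelian ideals matter. The filtration in its proof is a form of Kempf's optimal filtration \cite{Kem}. It corresponds to the operator $\beta+\|\beta\|^2I$ used by Lauret for Einstein solvmanifolds \cite{Lau}, and the positivity and trace properties below are essentially known from that theory. We give a direct proof.

\begin{lemma}\label{l:trace}
Let $\m$ be a nonabelian nilpotent Lie algebra. There exist nonzero abelian characteristic ideals $\m_1,\dots,\m_k$ and numbers $c_j>0$ with $\sum_jc_j>1$ such that $\Tr D=\sum_jc_j\Tr D_{|\m_j}$ for all derivations $D$ of $\m$.
\end{lemma}

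\begin{proof}
A basis $\{e_i\}$ and real weights $a_i$ define a filtration $F_u=\Span(e_i:a_i\ge u)$, $u\in\br$. We say that the basis is adapted to $F$. The weights are determined by $F$ up to order, and any two filtrations have a common adapted basis. Call $F$ a \emph{Lie filtration} if $[F_u,F_w]\subset F_{u+w}$ for all $u,w$. In terms of the structure constants, this means that $a_k\ge a_i+a_j$ whenever $c_{ij}^k\ne0$. For a fixed basis these inequalities define a closed convex cone of weights, and only finitely many cones arise as the basis varies. Therefore $\sum_i(a_i-1)^2$ attains its minimum on some Lie filtration $F$.

The minimiser is unique: otherwise we could average the weights of two minimisers in a common adapted basis. So $F$ is invariant under automorphisms, and the $F_u$ are characteristic ideals. In particular, $c_{ij}^k\neq0$ implies $a_k\ge\max(a_i,a_j)$. It follows that the weights $\max(a_i,0)$ also define a Lie filtration, so by minimality all $a_i\ge0$.

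If $b_i$ are the weights of a Lie filtration in a basis adapted to both it and $F$, then $a_i+\ve b_i$ define a Lie filtration for $\ve>0$. Hence
\begin{equation}\label{eq:var}
\sum\nolimits_i(a_i-1)b_i\ge0 .
\end{equation}
Let $a_-$ and $a_+$ be the least and the greatest of the $a_i$. As $\m$ is nonabelian, not all the $a_i$ equal $1$. Applying \eqref{eq:var} to the lower central series, for which all $b_i\ge1$, we get $a_+>1$. Rescaling the weights of $F$ shows that $\sum_ia_i(a_i-1)=0$, and so $a_-<1$.

Now let $D$ be a derivation. Replacing $D$ by $D^\br$ does not change its trace on any characteristic ideal, so we may assume that $D$ is diagonal in a basis adapted to $F$, with the eigenvalues $d_i$. Then \eqref{eq:var} applies to $b_i=\pm d_i$ and gives $\Tr D=\sum_ia_id_i=\int_0^\infty\Tr D_{|F_u}\,du$. Since $F_u=\m$ for $u\le a_-$,
\[
\Tr D=\frac1{1-a_-}\int_{a_-}^{a_+}\Tr D_{|F_u}\,du .
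\]
The right-hand side is a finite positive combination of the traces on nonzero proper characteristic ideals. Its coefficients do not depend on $D$, and their sum is $(a_+-a_-)/(1-a_-)>1$. It remains to apply induction on the dimension to those ideals which are not abelian.
\end{proof}

\section{Solvable algebras: proof of Theorem~\ref{t:solv}}\label{s:solv}

We arrange the argument so that it also applies to the algebras of Theorem~\ref{t:levi}. For solvable $\g$, the semisimple algebra $\s$ below is always zero.

\smallskip
\textbf{Necessity.} Let $\g$ be any metric Lie algebra with $\Ric<0$, and let $V\ne0$ be an abelian ideal. Give $\g/V$ the inner product of $V^\perp$, and let $\rho$ be its representation on $V$. For $v\in V$ we have $B(v,v)=0$. Dropping from the last sum in \eqref{eq:r} the terms with $E_i,E_j\in V^\perp$, we obtain $\ric(v)\ge\<(M-\ad_H)v,v\>$. As $\Tr M=0$, it follows that $\Tr(\ad_H)_{|V}>0$. So $H$ is expanding.

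\smallskip
\textbf{Sufficiency.} The following proposition supplies the inner product on an abelian ideal.

\begin{proposition}\label{p:mod}
Let $\h=\z\oplus\s\oplus\g'$ be a direct sum of ideals, where $\z$ is abelian, $\s$ is semisimple and $\g'$ has an inner product, and let $Y\in\g'$. Let $\rho$ be a representation of $\h$ on $V$ which is faithful on $\z$ and on $\s$, and such that $\Tr\rho(Y)_{|W}>0$ for every nonzero submodule $W$. Suppose that $V$ does not contain $\bc^2$ as a module over any ideal $\su(2)$ of $\s$. Then there are inner products on $\z$, $\s$ and $V$ such that, for the orthogonal sum $\h$,
\begin{enumerate}[{\rm (a)}]
\item $M<\rho(Y)^s$;
\item $\ric^\s(X_\s)-\frac12Q(X)\le0$ for all $X\in\h$, with strict inequality for all nonzero $X\in\z\oplus\s$. Here $X_\s$ is the $\s$-component of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof for $\s=0$]
By Lemma~\ref{l:lat}, applied to the $\g'$-submodules and the operators $\exp\rho(Z)$, $Z\in\z$, the trace of $\rho(Y)$ is positive on every nonzero $\g'$-submodule. Lemma~\ref{l:king} then gives an inner product on $V$ for which (a) holds if the sum defining $M$ is taken over an orthonormal basis of $\g'$ only. By Lemma~\ref{l:gen}, after a small perturbation $Q$ is positive definite on $\z$, which is (b). Finally, choose the inner product on $\z$ so large that the contribution of $\z$ to $M$ does not destroy (a).
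\end{proof}

The case $\s\ne0$ is proved in Section~\ref{s:levi}. We now set up the induction. The trace form $\Tr\ad$ changes when we pass to a quotient, so we carry along a fixed character $\tau$ and allow a small error in its direction.

\begin{proposition}\label{p:ind}
Let $\g$ have no simple ideals and no exceptional factors. Let $\tau$ be a character and let $Y\in\rg$ satisfy $\tau(Y)>0$. Suppose $\Tr(\ad_Y)_{|\ig}>0$ for every nonzero abelian ideal $\ig\subset\Ker\tau$. Then for every $\ve>0$ there is an inner product on $\g$ such that $\<Y,\cdot\>=\tau$ and
\begin{equation}\label{eq:ind}
r_Y(X)+\frac{(\Tr\ad_X)^2}{2\dim\g}-\ve\,\tau(X)^2<0\qquad\text{for all }X\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $\dim\g$. Suppose first that $\Ker\tau$ contains no nonzero nilpotent ideal. Then the solvable ideal $\rg\cap\Ker\tau$ is zero, so $\rg=\br Y$ is central. As there are no simple ideals, $\g=\br Y$, and we take $\|Y\|^2=\tau(Y)$.

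\emph{Step 1: the ideal $V$.} Otherwise, write $d(\ig)$ for the trace of $\ad_Y$ on an ideal $\ig$ of $\g$ or of a quotient of $\g$. By Lemma~\ref{l:trace}, $d$ is positive on all the nonzero nilpotent ideals of $\g$ lying in $\Ker\tau$. Among these, consider the ones with the least value of $d$, and let $V$ be one of the greatest dimension. Then $V$ is abelian, as otherwise Lemma~\ref{l:trace} would give $d(V)\ge(\sum c_j)d(V)>d(V)$. By construction,
\begin{equation}\label{eq:max}
d(\ig)>d(V)\quad\text{for every nilpotent ideal $\ig$ with } V\subsetneq\ig\subset\Ker\tau .
\end{equation}
Put $\h=\g/V$, and let $\rho$ be its representation on $V$. We keep the notation $Y$ and $\tau$ in $\h$.

\emph{Step 2: the quotient.} The ideal $[\g,\rg]+V$ is nilpotent and lies in $\Ker\tau$. So by \eqref{eq:max}, $d$ is positive on every nonzero ideal of $\h$ contained in $[\h,\rad\h]=[\h,\h]\cap\rad\h$. This has two consequences. First, the centre of $\h$ meets $[\h,\h]$ trivially. Second, if $\ig$ is a non-central abelian ideal of $\h$, then $d(\ig)=d([\h,\ig])>0$.

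Let $\z$ be the intersection of the centre of $\h$ with $\Ker\tau$. Let $\s$ be the sum of the simple ideals of $\h$ and $\mathfrak c$ its centraliser. Then $\h=\s\oplus\mathfrak c$, and $\mathfrak c$ contains $\z$ and $Y$. As $\tau(Y)\neq 0$, we have $\z\cap([\mathfrak c,\mathfrak c]+\br Y)=0$. Choose a complement $\g'$ to $\z$ in $\mathfrak c$ containing $[\mathfrak c,\mathfrak c]+\br Y$. Then $\h=\z\oplus\s\oplus\g'$ is a direct sum of ideals.

The triple $(\g',\tau,Y)$ satisfies the assumptions of the proposition. Indeed, a nonzero abelian ideal of $\g'$ lying in $\Ker\tau$ is a non-central ideal of $\h$. Clearly $\g'$ has no simple ideals. It has no exceptional factors, because its Levi subalgebra lifts to an ideal of a Levi subalgebra of $\g$, and $\g'$ is a subquotient of $\g$ as a module over it. Give $\g'$ the inner product provided by the induction hypothesis.

\emph{Step 3: the module.} The preimage in $\g$ of $\z\cap\Ker\rho$ is a nilpotent ideal in $\Ker\tau$ on which $d$ equals $d(V)$. By \eqref{eq:max}, $\rho$ is faithful on $\z$. If a simple ideal of $\s$ acted trivially on $V$, its preimage would be a central extension of it, and the derived algebra of this preimage would be a simple ideal of $\g$. So $\rho$ is faithful on $\s$. The submodules of $V$ are abelian ideals of $\g$ lying in $\Ker\tau$, and $\g$ has no exceptional factors. Hence Proposition~\ref{p:mod} applies, and we take the inner products it provides.

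\emph{Step 4: the estimate.} Let $X\in\h$ have the $\g'$-component $X'$, and let $v\in V$. In $\h\ltimes V$ we have $\Tr\ad_{X+v}=\Tr\ad^{\g'}_{X'}+\Tr\rho(X)$. Since $\dim\g\ge\dim\g'+\dim V$, the Cauchy--Schwarz inequality gives
\[
\frac{(\Tr\ad_{X+v})^2}{2\dim\g}\le\frac{(\Tr\ad^{\g'}_{X'})^2}{2\dim\g'}+\frac{(\Tr\rho(X))^2}{2\dim V}\le\frac{(\Tr\ad^{\g'}_{X'})^2}{2\dim\g'}+\frac12Q(X).
\]
Also $\tau(X)=\tau(X')$ and $r_Y^\h(X)=\ric^\s(X_\s)+r_Y^{\g'}(X')$. So by \eqref{eq:semi}, the left-hand side of \eqref{eq:ind} for $\h\ltimes V$ at $X+v$ is at most
\begin{multline*}
\Big(r_Y^{\g'}(X')+\frac{(\Tr\ad^{\g'}_{X'})^2}{2\dim\g'}-\ve\tau(X')^2\Big)\\
+\Big(\ric^\s(X_\s)-\frac12Q(X)\Big)+\<(M-\rho(Y)^s)v,v\> .
\end{multline*}
All three summands are nonpositive. If they all vanish, then $X'=0$ and $v=0$, and then $X=0$ by Proposition~\ref{p:mod}(b). Thus \eqref{eq:ind} holds for $\h\ltimes V$, and so does the equation $\<Y,\cdot\>=\tau$. Both pass to $\g$ by Section~\ref{ss:deg}, if we choose the complement to $V$ to contain $Y$.
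\end{proof}

Now let $\g\neq0$ have no simple ideals and no exceptional factors, and let $Y\in\rg$ be expanding. Take $\tau(X)=\Tr\ad_X$. Then $\tau(Y)=\Tr(\ad_Y)_{|\n}>0$ by Lemma~\ref{l:trace}. For $\ve=(2\dim\g)^{-1}$, Proposition~\ref{p:ind} gives an inner product with $H=Y$ and $\ric=r_Y<0$. For solvable $\g$ this proves Theorem~\ref{t:solv}. \qed

\begin{remark}
The nonzero abelian ideals of the standard filiform algebra $L_l$, $l\ge4$, are $\Span(X_k,\dots,X_l)$, $2\le k\le l$. The eigenvalues of a derivation on them form an arithmetic progression, so only the inequalities for $k=2$ and $k=l$ matter. This is \cite[Theorem~4]{NN}. The inequality of \cite[Theorem~3]{NN} for the Heisenberg algebra comes from the sum of the centre and the generalised eigenspaces whose eigenvalues have negative real part.
\end{remark}

\section{The cone of derivations: proof of Theorem~\ref{t:cone}}\label{s:cone}

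\begin{lemma}\label{l:cone}
Let $\g$ be any Lie algebra. An element $Y\in\rg$ is expanding if and only if $D=((\ad_Y)_{|\n})^\br$ is conjugate by an automorphism of $\n$ to an element of $\cC(\n)$.
\end{lemma}

\begin{proof}
Conjugating $\tg$, we may assume that $D\in\tg$. We show that each of the two properties is equivalent to the following one:
\begin{equation}\label{eq:E}
\Tr D_{|\ig}>0\quad\text{for every nonzero $D$-invariant ideal $\ig$ of }\n .
\end{equation}
Clearly \eqref{eq:E} implies both of them. Suppose \eqref{eq:E} fails. By Lemma~\ref{l:lat}, there is a nonzero ideal of $\n$ with nonpositive trace which is invariant under all the derivations commuting with $D$. By Lemma~\ref{l:trace}, we can pass to a characteristic ideal of it and obtain an abelian ideal $\ig$ of $\n$ with the same properties. It is $\tg$-invariant, so $D\notin\cC(\n)$.

The derivation $(\ad_Y)^\br$ of $\g$ is diagonalisable and maps $\g$ to $\n$, so $\g=\Ker(\ad_Y)^\br+\n$. For $X$ in this kernel, $(\ad_X)_{|\n}$ commutes with $D$. Hence $\ig$ is an ideal of $\g$, and $Y$ is not expanding.
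\end{proof}

Assertion (1) follows from Lemma~\ref{l:cone} and Theorem~\ref{t:solv}. For $Y\notin\n$ the algebra $\br Y\oplus\n$ has the nilradical $\n$, and $\n$ itself is not Ricci negative. So (2) follows from (1).

To prove (3), we claim that there is an inner product on $\n$ for which the weight spaces of $\tg$ are orthogonal and $\Ric^\n<D$. We prove this by induction on $\dim\n$, for any abelian algebra $\tg$ of diagonalisable derivations and any $D\in\tg$ with positive trace on the nonzero graded abelian ideals.

Among the nonzero graded ideals with the least trace of $D$, choose $V$ of the greatest dimension. As in Step~1 above, $V$ is abelian, and $D$ has positive trace on all the nonzero graded ideals of $\h=\n/V$. Give $\h$ the inner product from the induction hypothesis, and choose a homogeneous orthonormal basis $\{E_j\}$. Apply Lemma~\ref{l:king} to the operators $\rho(E_j)$ and $D_{|V}$. In the resulting inner product $D_{|V}$ is symmetric, so $M<D_{|V}$. By \eqref{eq:semi} with $Y=0$, we have $\Ric<D$ on $\h\ltimes V$. The claim follows from Section~\ref{ss:deg}, with a graded complement to $V$.

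By Lemma~\ref{l:trace}, $\Tr D>0$. Extend the inner product by $Y\perp\n$ and $\|Y\|^2=\Tr D$, so that $H=Y$. For $X\in\n$ we have $\Tr(D\ad_X)=0$, and \eqref{eq:r} gives
\[
\ric(cY+X)=-c^2\Tr D^2+\<(\Ric^\n-D)X,X\> ,
\]
which is negative definite. \qed

\begin{remark}\label{rem:LW}
In \cite{LW}, a derivation $D$ with $\Tr D>0$ is called Ricci negative if the extension $\br Y\ltimes\n$ by $D$ is Ricci negative. It is called strongly Ricci negative if, in addition, one can have $D$ symmetric and $Y\perp\n$. Theorem~\ref{t:cone} shows that $D$ is Ricci negative if and only if $D^\br$ is, and that for $D\in\tg$ both properties are equivalent to $D\in\cC(\n)$. This proves Conjectures~4.6, 4.7 and~4.12 of \cite{LW}. The cone of \cite[Section~5]{LW} is an open convex subset of $\cC(\n)$ containing all its generic elements, so the two cones coincide.
\end{remark}

\section{Levi factors: proof of Theorem~\ref{t:levi}}\label{s:levi}

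The algebras $\g$ and $\rg$ have the same nilradical. So by Lemma~\ref{l:cone}, one of them contains an expanding element if and only if the other does. In view of Section~\ref{s:solv}, this proves (1), and it proves (2) once Proposition~\ref{p:mod} is established for $\s\ne0$.

We will make $\s$ act far from skew-symmetrically, an idea used in \cite{Wil,ELW,Li}. This works only modulo a subalgebra, on which we need the Ricci curvature of $\s$ itself to be negative. Below we use twice the following elementary fact: if a quadratic form $\beta$ is negative definite on the kernel of a form $\omega\ge0$, then $\beta-u\omega$ is negative definite for large $u$.

\begin{lemma}\label{l:sub}
Let $\s$ be simple. Let $\q$ be a proper subalgebra if $\s$ is compact, and a minimal parabolic subalgebra otherwise. Then $\s$ has an inner product for which $\ric$ is negative definite on $\q$.
\end{lemma}

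\begin{proof}
Start with an inner product on $\s$ and with orthonormal bases $\{w_a\}$ for $\q$ and $v_1,\dots,v_N$ for $\q^\perp$. Let $\{E_i\}$ be their union and $\pi$ the orthogonal projection to $\q$. For $u\ge1$, declare the vectors $w_a$ and $u^{1-i}v_i$ orthonormal. By \eqref{eq:r}, the Ricci curvature of the new inner product is at most $\beta-\frac12u^2\omega$ on $\q$, where, in terms of the initial inner product,
\begin{align*}
\omega(X)&=\sum\nolimits_{i<k}\<[X,v_i],v_k\>^2,\\
\beta(X)&=-\tfrac12B(X,X)-\tfrac12\sum\nolimits_a\|[X,w_a]\|^2-\tfrac12\|\pi[X,v_1]\|^2+\tfrac14\sum\nolimits_{i,j}\<[E_i,E_j],X\>^2 .
\end{align*}
So it suffices to make $\beta$ negative definite on $\Ker\omega\subset\q$.

If $\s$ is compact, start with $-B$. For $X\in\Ker\omega$, the operator $\ad_X$ on $\q^\perp$ is skew-symmetric and triangular, hence zero. The elements of $\q$ commuting with $\q^\perp$ form a proper ideal of $\s$, so $\Ker\omega=0$.

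Let $\s$ be noncompact, with a Cartan involution $\theta$ and the restricted root spaces $\s_\lambda$, so that $\s_0=\m\oplus\ag$ and $\q=\m\oplus\ag\oplus\n_+$ (see \cite{Kna}). Let $\mu$ be the highest restricted root. As $\s$ is simple, the centraliser of $\n_+$ is $\s_\mu$. Start with the inner product obtained from $-B(\cdot,\theta\cdot)$ by multiplying the lengths in all the $\s_\lambda$, $\lambda\ne0,\mu$, by a large number $R$. Choose the bases from the spaces $\s_\lambda$, with the $v_i$ ordered by nondecreasing height of their roots. In particular, $v_1\in\s_{-\mu}$.

Let $X=X_\m+A+X_+\in\Ker\omega$. On $\s/\q$, the element $X_\m$ acts skew-symmetrically within each root space, $A$ acts diagonally, and $X_+$ raises the height. So $\omega(X)=0$ implies $[X_\m+X_+,\s]\subset\q$. Since $B(\q,\n_+)=0$, the element $X_\m+X_+$ centralises $\n_+$. Thus $\Ker\omega\subset\ag\oplus\s_\mu$.

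The root spaces are orthogonal, and it follows that $\ag$ and $\s_\mu$ are $\beta$-orthogonal. For $A\in\ag$, only the pairs from $\s_\lambda\times\s_{-\lambda}$, $\lambda\ne0$, contribute to the last sum in $\beta$. Hence $\beta(A)\le(-\frac12+O(R^{-2}))\|A\|^2$.

For $Z\in\s_\mu$ we have $B(Z,Z)=0$. The elements of $\s_0$ act on $\s_\mu$ by normal operators, so the pairs from $\s_0\times\s_\mu$ and $\s_\mu\times\s_0$ in the last sum cancel the terms $-\frac12\|[Z,w_a]\|^2$ with $w_a\in\s_0$. In any other contributing pair both vectors have been rescaled, and these pairs give $O(R^{-4})\|Z\|^2$. Finally, $\ad_{v_1}:\s_\mu\to\s_0$ is injective, by the representation theory of the copy of $\slg(2,\br)$ generated by $v_1$ and $\theta v_1$. So $\beta(Z)\le(-cR^{-2}+O(R^{-4}))\|Z\|^2$ with $c>0$ independent of $R$. For large $R$, the form $\beta$ is negative definite on $\ag\oplus\s_\mu$.
\end{proof}

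\begin{proof}[Proof of Proposition~\ref{p:mod} for $\s\ne0$]
For each simple ideal $\s_p$ of $\s$, let $\mathcal A_p$ be the associative algebra generated by $\rho(\s_p)$ and the identity. It is semisimple. We choose an element $T_p\in\mathcal A_p$, diagonalisable over $\br$, as follows.

If $\s_p$ is noncompact, let $T_p=\rho(A)$, with $A$ in the open positive Weyl chamber of $\ag$. If $\s_p$ is compact, take a nontrivial irreducible $\s_p$-submodule $W\subset V$. The restriction of $\mathcal A_p$ to $W$ is a full matrix algebra over $\br$, $\bc$ or $\mathbb H$. The matrices are of size at least two, as otherwise $\s_p=\su(2)$ and $W=\mathbb H=\bc^2$. Let $T_p$ be an idempotent which is neither zero nor the identity on $W$.

Let $\q_p$ be the subalgebra of those $X\in\s_p$ for which $\rho(X)$ has no components in the negative eigenspaces of $\ad_{T_p}$. In the first case $\q_p$ is a minimal parabolic subalgebra. In the second case it is the stabiliser of $T_pV$, which is a proper subalgebra. By Lemma~\ref{l:sub}, there is an inner product on $\s$ with $\ric^\s<0$ on $\q=\bigoplus_p\q_p$.

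The $T_p$ commute. Let $V_1,\dots,V_k$ be the eigenspaces of $T=\sum_pT_p$, in the order of increasing eigenvalues. They are invariant under $\rho(\z\oplus\g')$. So for $i\ne j$, the block $X_{ij}:V_j\to V_i$ of $\rho(X)$ depends only on $X_\s$.

Suppose that $X=\sum_pX_p\in\s$ and that $X_{ij}=0$ for all $i<j$. Let $P_p\in\mathcal A_p$ be the component of $\rho(X_p)$ for an eigenvalue $c<0$ of $\ad_T$. Then $\sum_pP_p=0$. On $\mathcal A_p$ the operator $\ad_{T_p}$ equals $\ad_T$, and on the other $\mathcal A_{p'}$ it vanishes. Applying it, we get $P_p=0$. Hence $X\in\q$.

By Lemma~\ref{l:lat}, applied to the operators $\exp\rho(X)$, $X\in\z\oplus\s$, the trace of $\rho(Y)$ is positive on every nonzero $\g'$-submodule of $V$. As in the case $\s=0$, choose an inner product on each $V_i$ such that (a) holds on $V_i$ with the sum taken over $\g'$, and such that no nonzero element of $\rho(\z)_{|V_i}$ is skew-symmetric. Make the $V_i$ orthogonal, and multiply the lengths in $V_i$ by $u^{-i}$, $u\ge1$. This preserves both properties. In terms of the norms for $u=1$,
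\[
Q(X)\ge\frac12\sum_{i<j}\|u^{j-i}X_{ij}+u^{i-j}X_{ji}^t\|^2\ge\frac{u^2}4\sum_{i<j}\|X_{ij}\|^2-\frac1{2u^2}\sum_{i<j}\|X_{ji}\|^2 .
\]
The form $\sum_{i<j}\|X_{ij}\|^2$ on $\s$ has its kernel in $\q$. So for large $u$ we have $\ric^\s(X_\s)-\frac12Q(X)<0$ whenever $X_\s\ne0$. As $Q$ is positive definite on $\z$, this gives (b).

Finally, multiply the inner product on $\z\oplus\s$ by a large constant. The quadratic forms $\ric^\s$ and $Q$ do not change, while the contribution of $\z\oplus\s$ to $M$ becomes arbitrarily small. This gives (a).
\end{proof}

\section{Simple ideals: proof of Theorem~\ref{t:split}}\label{s:split}

We degenerate a semisimple algebra along a principal three-dimensional subalgebra and correct the inner product to the second order. A similar use of the linearised curvature operator is made in \cite{AL} for nilpotent algebras.

\begin{proposition}\label{p:ss}
Let $\s$ be a split semisimple algebra of rank at least two, or a quasi-split simple algebra other than $\slg(2,\br)$, $\slg(2,\bc)$ and $\su(2,1)$. Then $\s$ is Ricci negative.
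\end{proposition}

\begin{proof}
Being quasi-split, $\s$ contains a regular nilpotent element, and hence a principal subalgebra $\h\cong\slg(2,\br)$. The $\h$-module $\s$ is the sum of irreducible modules of dimensions $2m+1$, where $m\ge1$ runs over the exponents of $\s^\bc$ \cite{Kos}. Choose a Cartan involution $\theta$ of $\s$ preserving $\h$ \cite{Mos}, and put $(X,X')=-B(X,\theta X')$. Let $V=\h^\perp\neq0$, let $\pi$ be the orthogonal projection to $V$, and let $\rho$ be the representation of $\h$ on $V$. Then $\rho(X)^t=-\rho(\theta X)$.

\emph{Step 1: the inner product on $\h$.} Choose a basis with $[e_2,e_3]=e_1$, $[e_3,e_1]=e_2$ and $[e_1,e_2]=-e_3$, such that $\theta$ fixes $e_3$ and negates $e_1$ and $e_2$. For $\delta>0$, declare $E_1=e_1$, $E_2=\sqrt{2+\delta}\,e_2$ and $E_3=\sqrt{2+\delta}\,e_3$ orthonormal. By \cite[Theorem~4.3]{Mil}, $\ric^\h$ is diagonal, with the entries
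\[
2\delta+\tfrac12\delta^2,\qquad\tfrac12\big(1-(3+\delta)^2\big),\qquad-\delta-\tfrac12\delta^2 .
\]
The form $Q\ge0$ is also diagonal, and $Q(E_1)>0$ does not depend on $\delta$. Fix $\delta$ so small that $\ric^\h-Q<0$. Each $A_j=\rho(E_j)$ is symmetric or skew-symmetric, so $M=0$.

\emph{Step 2: the expansion.} Let $\{v_i\}$ be an orthonormal basis of $V$ consisting of eigenvectors of $\theta$, and let $\alpha$ be a symmetric operator on $V$. Declare the vectors $E_j$ and $\ve e^{\ve^2\alpha}v_i$ orthonormal. In this basis $E_j$ acts on $V$ by $e^{-\ve^2\alpha}A_je^{\ve^2\alpha}$. The bracket on $V$ has the $V$-component $\ve\pi[\cdot,\cdot]+O(\ve^3)$ and the $\h$-component $O(\ve^2)$. So by \eqref{eq:r}, the matrix of the Ricci curvature is
\[
\begin{pmatrix}\ric^\h-Q+O(\ve^2)&O(\ve^3)\\ O(\ve^3)&\ve^2(\Omega+L\alpha)+O(\ve^4)\end{pmatrix},
\]
where $L\alpha=-\sum_j[A_j^t,[A_j,\alpha]]$ is the derivative of $M$, and
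\[
(\Omega v,v)=-\tfrac12B(v,v)-\tfrac12\sum\nolimits_i\|\pi[v,v_i]\|^2+\tfrac14\sum\nolimits_{i,j}([v_i,v_j],v)^2 .
\]
The mixed term of order $\ve$ vanishes, because $\Tr(\rho(X)^t\,\pi(\ad_v)_{|V})=-B(\theta X,v)=0$ for $X\in\h$ and $v\in V$.

The map $L$ is self-adjoint on the space of symmetric operators, and its kernel consists of those commuting with $\rho(\h)$. So we can choose $\alpha$ such that $\Omega+L\alpha$ is the orthogonal projection $\Omega_0$ of $\Omega$ to $\Ker L$. The eigenspaces of $\Omega_0$ are submodules, and the orthogonal projection $\pi_W$ to any submodule $W$ lies in $\Ker L$. Therefore it suffices to prove that $\Tr(\Omega\pi_W)<0$ for every irreducible submodule $W\subset V$. Indeed, then $\Omega_0<0$, and $\Ric<0$ for small $\ve$.

\emph{Step 3: the traces.} Let $C=\sum_a\rho(u_a)^t\rho(u_a)$, where $\{u_a\}$ is a $(\cdot,\cdot)$-orthonormal basis of $\h$. This is the Casimir operator of $\h$ relative to $B_{|\h}$. For an eigenvector $v\in V$ of $\theta$, the invariance of $B$ gives
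\[
\sum\nolimits_{i,j}([v_i,v_j],v)^2=\sum\nolimits_i\|\pi[v,v_i]\|^2=\|\ad_v\|^2-2(Cv,v)=((I-2C)v,v).
\]
All the forms involved are $\theta$-invariant. So $\Omega=\frac12\theta-\frac14(I-2C)$, and $I-2C\ge0$.

Let $\dim W=2m+1$. The involution $\theta$ reverses the eigenvalues of the symmetric operator $\rho(e_1)$. Hence $\Tr(\theta\pi_W)=(\theta w,w)$, where $w\in W$ is a unit vector commuting with $e_1$. If $\s$ is split, the centraliser of the regular element $e_1$ is a Cartan subalgebra on which $\theta=-I$, and we get $\Tr(\Omega\pi_W)\le-\frac12$.

In general, $(\theta w,w)\le1$. The trace form of $\h$ on $W$ is $\kappa_m=\frac16m(m+1)(2m+1)$ times the Killing form of $\h$. So $\Tr C_{|W}=3\kappa_m/\kappa$, where $\kappa$ is the sum of the $\kappa_{m'}$ over all the exponents $m'$, and
\[
\Tr(\Omega\pi_W)\le\frac{1-2m}4+\frac{3\kappa_m}{2\kappa}.
\]
This is negative for $m\ge4$. For $m=1,2,3$ it is negative provided that $\kappa>6$, $\kappa>10$ and $\kappa>84/5$ respectively. For the non-split algebras under consideration, $\s^\bc$ is of type $A_n$ with $n\ge3$, $D_n$ with $n\ge4$, $E_6$, or the sum of two copies of a simple algebra of rank at least two. In all these cases $\kappa\ge20$, except for $A_2+A_2$, where $\kappa=12$ and $m\le2$.
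\end{proof}

To prove Theorem~\ref{t:split}, we only need to show sufficiency. Write $\g=\s\oplus\g'$, where $\s$ is the sum of the simple ideals. The algebra $\g'$ contains an expanding element, and has neither simple ideals nor compact Levi factors. So it is Ricci negative by Theorem~\ref{t:levi}. Unless exactly one ideal of $\s$ is isomorphic to $\slg(2,\br)$, Proposition~\ref{p:ss} shows that $\g$ is a direct sum of Ricci negative algebras, and we take the product metric.

In the remaining case, $\g=\slg(2,\br)\oplus\g''$ with $\g''$ nonzero and Ricci negative. Every algebra of this form is Ricci negative by \cite[Theorem~3.1]{Li}. This is the only place where our proofs rely on that preprint. \qed

\section{Open questions}\label{s:q}

The theorems above, together with the obstruction for compact simple ideals, decide whether a Lie algebra is Ricci negative, except in the first two situations below.

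\begin{enumerate}
\item Can exceptional factors be allowed in Theorem~\ref{t:levi}(2)? Our proof needs a splitting of $V$ into $\g'$-submodules which is not preserved by $\su(2)$. There may be none when $\su(2)$ acts by quaternionic scalars. We suspect that the criterion can then fail near the boundary of $\cC(\n)$, but we have no proof.

\item Which algebras having a noncompact simple ideal not covered by Theorem~\ref{t:split} are Ricci negative? In particular, we do not know the answer for $\slg(2,\bc)$ and $\su(2,1)$ themselves.

\item Is there a criterion in terms of abelian ideals for homogeneous spaces with nontrivial isotropy?
\end{enumerate}

\end{document}
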